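# The 3D Peskin problem beyond Lipschitz data: fractal membranes, nonlinear tension, and the stability threshold of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Peskin problem is well posed for membranes that are close to an affine map, relative to the size of that map, at every point and every small scale. Such data need not be Lipschitz, need not satisfy the arc-chord condition, and can have Hausdorff dimension larger than 2. For Hookean and strain-hardening tension laws, data of this class that are uniformly close to the sphere give global solutions, which converge exponentially in every $C^k$ norm. For strain-softening laws the sphere is not asymptotically stable.

## 1. Introduction

Let $\mathbb S\subset\mathbb R^3$ be the unit sphere, $B(p,r)=\{x\in\mathbb S:|x-p|\le r\}$ and $P_x=I-x\otimes x$. For $X:\mathbb S\to\mathbb R^3$, we view $\nabla X(x)$ as a $3\times3$ matrix annihilating $x$. Matrices carry the Frobenius norm. The Peskin problem, as formulated in [2], is

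$$\partial_tX=N(X),\qquad N(X)(x)=\int_{\mathbb S}G(X(x)-X(x'))\,\operatorname{div}\Sigma(\nabla X)(x')\,dx',\tag{1.1}$$

$$G(z)=\frac1{8\pi}\Big(\frac I{|z|}+\frac{z\otimes z}{|z|^3}\Big),\qquad \Sigma(Z)=\mathcal T(|Z|)\frac Z{|Z|}.$$

We assume throughout that the tension $\mathcal T\in C^\infty(0,\infty)$ satisfies

$$\mathcal T>0,\qquad \mathcal T'\ge0,\qquad |\lambda^j\mathcal T^{(j)}(\lambda)|\le C_0\mathcal T(\lambda)\quad(j=1,2,3).\tag{1.2}$$

This includes all power laws $\lambda^q$, $q\ge0$. Put $\beta(\lambda)=\lambda\mathcal T'(\lambda)/\mathcal T(\lambda)-1$. The Hookean law is $\mathcal T(\lambda)=\lambda$, for which $\beta=0$ and $\operatorname{div}\Sigma(\nabla X)=\Delta X$.

### Previous results

* García-Juárez, Kuo, Mori and Strain [2] proved local well-posedness and smoothing for data in the little Hölder space $h^{1,\gamma}$ satisfying the arc-chord condition $|X_0(x)-X_0(x')|\ge c|x-x'|$.
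* Chen, Hu and Nguyen [3] proved local well-posedness, with nonlinear tension, for Lipschitz arc-chord data close to a smooth map in a critical norm.
* García-Juárez, Haziot, Kuo, Mori and Zhou [1] proved the best global result I know of. For the Hookean law and $\|X_0-\mathrm{id}\|_{W^{1,\infty}}\le\varepsilon\ll1$, the solution is global. It converges in $C^1$ to a conformally parametrized sphere of radius $r_\infty$, with error $C\varepsilon e^{-8t/(35r_\infty)}$.

All three results require bi-Lipschitz data. In two dimensions, Chen and Nguyen [4] allow Hookean data in $\dot B^1_{\infty,\infty}$ but keep an arc-chord condition, and García-Juárez and Haziot [5] prove stability of circles for general tension.

### New results

**Definition.** Let $K\ge2$. A map $X:\mathbb S\to\mathbb R^3$ is *$(K,\varepsilon)$-affine below $r_0$* if for every $p\in\mathbb S$ and $0<r\le r_0$ there is a matrix $A\neq0$ such that

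$$Ap=0,\qquad |Av|\ge\frac{|A||v|}K\ \ (v\perp p),\qquad |X(x)-X(p)-A(x-p)|\le\varepsilon|A|r\ \ \text{on }B(p,r).\tag{1.3}$$

For fixed $K$, $r_0\le\varepsilon$ and $M\ge1$, let $\mathcal A(\varepsilon,r_0,M)$ be the set of such maps with $M^{-1}\le|X(x)-X(x')|\le M$ whenever $|x-x'|\ge r_0$.

No upper or lower bound on $|A|$ is imposed. A *solution* is a map, continuous on $[0,T]\times\mathbb S$, which for $t>0$ is a $C^1$ family of smooth embeddings satisfying (1.1). It is a *smooth solution* if this also holds at $t=0$.

**Theorem 1 (large data, local in time).** For every $K\ge2$ there are $\varepsilon_0>0$ and $C_1\geq1$, depending only on $K,C_0$, with the following property. Given $r_0\le\varepsilon\le\varepsilon_0$ and $M\ge1$, there are $T,C_*>0$ such that each $X_0\in\mathcal A(\varepsilon,r_0,M)$ is the datum of a solution on $[0,T]$, and:

* **(a)** $X(t)\in\mathcal A(C_1\varepsilon,r_0,6M)$. For each $k$ and $t_0>0$, $\|\nabla X(t)\|_{C^k}$ is bounded on $[t_0,T]$ uniformly in $X_0$.
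* **(b)** $X$ is unique among solutions that, for all small $t$, are $(K,C_1\varepsilon_0)$-affine below some fixed scale.
* **(c)** For two data in the class, $\sup_{t\le T}\|X(t)-X'(t)\|_\infty\le C_*\|X_0-X_0'\|_{C^{1/2}}$.

**Theorem 2 (global stability and its threshold).**

**(a)** Suppose that either

* $\mathcal T(\lambda)=\lambda$, and $\mathcal G$ is the orientation-preserving Möbius group of $\mathbb S$; or
* $\beta(\sqrt2)>0$, and $\mathcal G=SO(3)$.

For every $K\ge2$ and $r_0\le\varepsilon_0$ there is $\mu>0$ such that the following holds. If $X_0$ is $(K,\varepsilon_0)$-affine below $r_0$ and $\|X_0-\mathrm{id}\|_\infty\le\mu$, then the solution is global. Moreover, there are $b\in\mathbb R^3$ and $\psi\in\mathcal G$ such that, for every $k$,

$$\|X(t)-b-r_\infty\psi\|_{C^k}\le C_k\|X_0-\mathrm{id}\|_{C^{1/2}}\,e^{-\omega t},\qquad t\ge1.$$

Here $\frac{4\pi}3r_\infty^3$ is the conserved volume and $\omega$ is the spectral gap of the linearization at $r_\infty\mathrm{id}$. In the Hookean case $\omega=8/(35r_\infty)$. In the second case

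$$\omega\ge\nu\min\Big\{\frac{\beta(\sqrt2r_\infty)}5,\frac8{35}\Big\},\qquad \nu=\frac{\mathcal T(\sqrt2r_\infty)}{\sqrt2r_\infty^2}.$$

**(b)** If $\beta(\sqrt2)<0$, the linearization at $\mathrm{id}$ has a positive eigenvalue. There are smooth data, arbitrarily $C^\infty$-close to $\mathrm{id}$, whose solutions do not converge in $C^1$ to any map $b+rOx$ with $r>0$, $O\in SO(3)$.

For $\mathcal T=\lambda^q$, the sphere is therefore asymptotically stable modulo symmetries exactly when $q\ge1$. Other radii reduce to radius one by rescaling $\mathcal T$.

**Corollary 3.** For the Hookean law there is $\epsilon>0$ with the following property. For every $(1+\epsilon)$-quasiconformal homeomorphism $f$ of $\mathbb R^3$, the datum $f|_{\mathbb S}$ gives a global solution. It is smooth for $t>0$ and converges exponentially in every $C^k$ to a conformally parametrized round sphere.

### Data covered

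1. If $X_0=\mathrm{id}+Y_0$ with $Y_0$ small in $W^{1,\infty}$, take $A=P_p$. Since $\|Y_0\|_{C^{1/2}}\le C\|Y_0\|_{W^{1,\infty}}$, Theorem 2 contains the global existence and decay statement of [1].
2. Suppose $X_0$ is $\Lambda$-bi-Lipschitz, with $\Lambda$ arbitrary, and sufficiently close (depending on $\Lambda$) to a smooth map in $B^1_{\infty,\infty}$. A Zygmund function $Y$ is within $Cr\|Y\|_{B^1_{\infty,\infty}}$ of an affine function on each disc of radius $r$. Hence (1.3) holds for small $r$ with $K=6\Lambda^2$.
3. Corollary 3 applies to $f(x)=p+|x-p|^a(x-p)$, with $p\in\mathbb S$ and $|a|$ small. This datum is not Lipschitz if $a<0$, and it violates the arc-chord condition if $a>0$.
4. Corollary 3 applies to membranes of Hausdorff dimension larger than 2, hence of infinite area (Section 7).

Large corners, and non-Hookean laws with $\beta(\sqrt2)=0$ in Theorem 2, are not treated.

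### Method

We attach a natural time to each point and scale of the datum, and freeze the equation at the corresponding matrix $A$. The matrices drift without bound, but only by a small power of the ratio of scales. The frozen linear equation absorbs such losses.

Freezing coefficients in time-weighted Hölder norms follows [3]. The frozen symbol is from [2], and the Hookean spectrum is from [1]. Almost affine maps come from quasiconformal geometry (see [7]). Hershkovits [8] started mean curvature flow from Reifenberg sets, by different methods.

We use the following result from [2, Theorems 1.2, 1.3 and 7.1]. An arc-chord datum in $h^{1,\gamma}$, $0<\gamma<1$, has a unique local solution in $C_th^{1,\gamma}\cap C^1_th^\gamma$. This solution is smooth for $t>0$, and the existence time is locally uniform in $h^{1,\gamma}$. By compactness this gives:

**(E)** Smooth solutions are unique, and they continue as long as their $C^{1,1/10}$ norm and bi-Lipschitz constant stay bounded.

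Smooth solutions conserve the enclosed volume and do not increase the energy $\mathcal E(X)=\int\mathcal W(|\nabla X|)$, where $\mathcal W'=\mathcal T$ [2].

**Conventions.** Set

$$\alpha=\frac1{10},\qquad n_0=C_0+12,\qquad \eta=\frac1{100n_0},\qquad \delta=\sqrt\varepsilon .$$

In Sections 2–5, $C$ depends only on $K,C_0$, while $C_*$ may also depend on $\mathcal T,\varepsilon,r_0,M$. We assume $\varepsilon\le\varepsilon_1(K,C_0)$ with $\varepsilon_1$ small. We then choose $\tau_*$ small, and finally $T\le\min(1,\tau_*/16)$ small, both depending on the same parameters as $C_*$. The constants $C_*$ do not depend on these last two choices. We write $[\cdot]_{\alpha,\Omega}$ for the Hölder seminorm, $D_R$ for the closed planar disc, and $\langle y\rangle=1+|y|$.

## 2. Frames

Fix $X_0\in\mathcal A(\varepsilon,r_0,M)$. A *frame* is a triple $F=(p,r,A)$ with $r\le r_0$ satisfying (1.3) for $X_0$. Its stretch, length and time are

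$$\lambda=|A|,\qquad \ell=r\lambda,\qquad \tau=r\lambda^2/\mathcal T(\lambda).$$

By (1.3),

$$\ell/(2K)\le|X_0(x)-X_0(p)|\le2\ell\qquad\text{if }|x-p|=r.\tag{2.1}$$

**Lemma 4.** Let $F,F'$ be frames with $|p-p'|\le r_0$, and put $d=\max(r,r',|p-p'|)/\min(r,r')$. Then

$$\frac{|A'-A|}\lambda+\Big|\frac{\tau'/r'}{\tau/r}-1\Big|\le C\varepsilon d^{\eta/4}.\tag{2.2}$$

In particular, $\lambda'/\lambda$ and $(\tau'/r')/(\tau/r)$ lie in $[\frac12d^{-\eta/4},2d^{\eta/4}]$. Every frame satisfies

$$\lambda^{\pm1},\ (\tau/r)^{\pm1}\le C_*r^{-\eta/4}\le C_*\tau^{-\eta}.\tag{2.3}$$

*Proof.* First let $B(p',r')\subset B(p,r)$ with $r'\ge r/2$. For $x,\bar x\in B(p',r')$ we have $|(A-A')(x-\bar x)|\le2\varepsilon(\lambda+\lambda')r$. Diameters of the boundary circle have length at least $r'$ and take every direction orthogonal to $p'$. Also $|(A-A')p'|=|A(p'-p)|\le\varepsilon\lambda$. Hence $|A-A'|\le C\varepsilon\min(\lambda,\lambda')$. By (1.2), $\tau/r$ changes by a factor $1+O(\varepsilon)$.

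In general, $F$ and $F'$ are joined by at most $C(1+\log d)$ such steps: enlarge the radius, move the centre, then shrink the radius. Since $(1+C\varepsilon)^{C(1+\log d)}-1\le C\varepsilon d^{\eta/4}$, we get (2.2). The lower bounds follow by exchanging $F$ and $F'$.

For $r=r_0$, (2.1) gives $\lambda^{\pm1}\le C_*$. Comparison with such a frame gives (2.3). ∎

Thus the class consists of embeddings with uniformly bounded $C^{3/4}$ seminorm. Within it, uniform convergence implies $C^{1/2}$ convergence. It is closed under uniform limits, because for fixed $(p,r)$ the matrices $A$ range in a compact set not containing $0$.

**Lemma 5.** $X_0$ is a uniform limit of smooth embeddings in $\mathcal A(C\varepsilon,r_0,2M)$.

*Proof.* Let $X^a$ be the convolution of $X_0$ with a standard zonal mollifier of radius $a\ll r_0$. This convolution multiplies linear functions by $1+O(a^2)$. For a frame $(p,2a,A)$, (1.3) therefore gives

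$$|X^a(p)-X_0(p)|\le C\varepsilon a|A|,\qquad |\nabla X^a-A|\le C\varepsilon|A|\ \text{ on }B(p,a).$$

The second bound shows that $X^a$ is an immersion and gives (1.3), with $C\varepsilon$, for $r\le a$. For a frame with $r\ge a$, the first bound and Lemma 4 give

$$|X^a-X_0|\le C\varepsilon a(r/a)^\eta\lambda\le C\varepsilon r\lambda\quad\text{on }B(p,r).$$

So its matrix also serves for $X^a$. The condition involving $2M$ holds for small $a$, and injectivity follows from (2.1). ∎

### Rescaling

Identify $p^\perp$ with $\mathbb R^2$ and use the stereographic chart

$$\phi(z)=\frac{(4-|z|^2)p+4z}{4+|z|^2},\qquad \Phi(y)=\phi(ry).$$

Then $\Phi(D_R)\subset B(p,Rr)$ and $B(p,r)\subset\Phi(D_2)$. The conformal factor of $\phi$ at $ry$ is $c(y)=(1+r^2|y|^2/4)^{-1}$. For $1\le R\le r_0/r$,

$$\|c-1\|_{C^\alpha(D_R)}+\|D\phi(r\,\cdot)-D\phi(0)\|_{C^\alpha(D_R)}\le C\varepsilon.\tag{2.4}$$

On the sphere or the plane, write

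$$J[g,\Psi](x)=\int g(x,x')\operatorname{div}\Psi(x')\,dx',\qquad g_X(x,x')=G(X(x)-X(x')).$$

Fields $\Psi$ on the sphere are smooth and satisfy $\Psi(x)x=0$. Rescale maps, kernels and fields by

$$W^F=\frac{W\circ\Phi}\ell,\qquad g^F=\ell\,g(\Phi,\Phi),\qquad \Psi^F=\frac{(\Psi\circ\Phi)\,D\phi(r\,\cdot)}{\mathcal T(\lambda)},$$

and use the time $s=t/\tau$. Put $\hat A=\lambda^{-1}A|_{p^\perp}$ and $\Sigma_F(Z)=\Sigma(\lambda Z)/\mathcal T(\lambda)$. Conformality of $\phi$ and homogeneity of $G$ give the exact identities

$$\tau J[g,\Psi]^F=J[g^F,\Psi^F],\qquad (g_X)^F=g_{X^F},\qquad \Sigma(\nabla X)^F=c\,\Sigma_F(\nabla X^F/c).\tag{2.5}$$

The *frozen operator* is

$$L_FU=J[g_{\hat A},\mathcal C\nabla U],\qquad g_{\hat A}(y,z)=G(\hat A(y-z)),\qquad \mathcal C=D\Sigma_F(\hat A).$$

Forcing terms are measured by the seminorm

$$\|f\|_\sharp=\sup_{R\ge1}R^{-1/2}[f]_{\alpha,D_R}.$$

Finally, set $R_0=r_0/(6r)$. By (2.3), $R_0\ge1$ when $\tau\le\tau_*$.

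## 3. Linear estimates

**Lemma 6.** Let $U=W^F$, where $W$ is a $C^1$ family of smooth maps on $\mathbb S$, and let $f=\partial_sU-L_FU$. Let $0\le s_1<s\le1$. Suppose that, for some $3\times2$ matrix $Z$ and some $b\geq0$,

$$|U(s_1,y)-U(s_1,0)-Zy|\le b\langle y\rangle^{3/2},\qquad \|f(s')\|_\sharp\le b\,s'^{-7/8}\quad(s_1<s'<s).$$

Then $|U(s,y)-U(s,0)-Zy|\le Cb$ on $D_2$. If $s-s_1\ge1/16$, then also $\|\nabla U(s)-Z\|_{C^\alpha(D_2)}\le Cb$.

*Proof.* Write $\hat A=OS$, with $O$ isometric and $S$ symmetric positive. Integrate the Stokes symbol $|k|^{-2}(I-k\otimes k/|k|^2)$ in the direction normal to the range of $O$. This shows, as in [2], that $-L_F$ has symbol

$$m(\xi)=\frac{I+v\otimes v}{4\det S\,|S^{-1}\xi|}\,\Gamma(\xi),\qquad \Gamma(\xi)=|\xi|^2I+\beta(\lambda)\,\hat A\xi\otimes\hat A\xi .$$

Here $v$ is a unit vector in the range of $O$ orthogonal to $OS^{-1}\xi$.

Since $-1\le\beta\le C_0$ and $|\hat A\xi|^2\le(1-K^{-2})|\xi|^2$, we have $\Gamma\ge K^{-2}|\xi|^2$. Conjugation by $\Gamma^{1/2}$ turns $m$ into a symmetric matrix bounded below by $|\xi|/C$. Hence $|e^{-am(\xi)}|\le Ce^{-a|\xi|/C}$ for $a>0$. Moreover, $m$ is homogeneous of degree one and uniformly smooth on $|\xi|=1$. A dyadic decomposition in $\xi$ shows that the kernel $Q_a$ of $e^{aL_F}$ satisfies

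$$\int Q_a=I,\qquad |\nabla^jQ_a(y)|\le Ca^{-2-j}\langle y/a\rangle^{-3-j}\quad(j\le2).$$

Both $U$ and $f$ are bounded, and $\nabla^2U=O(\langle y\rangle^{-3})$. Duhamel's formula reads

$$U(s)=Q_{s-s_1}*U(s_1)+\int_{s_1}^sQ_{s-s'}*f(s')\,ds'.$$

Consider the first term. For $y\in D_2$, $a\le1$ and $|z|\ge4$, the kernels $Q_a(y-z)-Q_a(-z)$ and $\nabla^jQ_a(y-z)$, $j=1,2$, are $O(|z|^{-4})$. They reproduce increments and derivatives of affine functions, and they are integrable against $\langle z\rangle^{3/2}$. This gives both bounds for the first term.

For the second term and $y\in D_2$, use $|f(z)-f(y)|\le C\|f\|_\sharp|z-y|^\alpha\langle z-y\rangle^{1/2}$. On $D_2$ it gives

$$|Q_a*f-f|\le C\|f\|_\sharp,\qquad |\nabla^jQ_a*f|\le Ca^{\alpha-j}\|f\|_\sharp\quad(j=1,2).$$

The increment and gradient bounds follow by integration in time. The Hölder bound follows because, for $s\ge1/16$ and $\rho\le4$,

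$$\int_0^s\min\{(s-s')^{\alpha-1},\rho(s-s')^{\alpha-2}\}\,s'^{-7/8}ds'\le C\rho^\alpha.\qquad∎$$

For a kernel $g$ on $\Omega\times\Omega$, let

$$\kappa_\Omega(g)=\sup_{x\ne x'}\sum_{i,j\in\{0,1\}}|x-x'|^{1+i+j}\,|\nabla_x^i\nabla_{x'}^jg|.$$

If $X,X'$ are $\Lambda$-bi-Lipschitz on a disc or on $\mathbb S$, then

$$\kappa(g_X)\le C\Lambda^5,\qquad \kappa(g_X-g_{X'})\le C\Lambda^6\|\nabla(X-X')\|_\infty.\tag{3.1}$$

This follows from the chain rule and the bound $|\nabla^jG(z)-\nabla^jG(z')|\le C|z-z'|\min(|z|,|z'|)^{-2-j}$, which holds for all $z,z'\neq0$.

**Lemma 7.** On the sphere, $\|J[g,\Psi]\|_{C^\alpha}\le C\kappa_{\mathbb S}(g)\|\Psi\|_{C^\alpha}$. For a frame with $\tau\le\tau_*$, with suprema taken over $1\le R\le3R_0$,

$$\|J[g^F,\Psi^F]\|_\sharp\le C\sup_RR^{-1/2}\kappa_{D_R}(g^F)[\Psi^F]_{\alpha,D_R}+C_*\tau^{1/3}\kappa_{\mathbb S}(g)\|\Psi\|_{C^\alpha},\tag{3.2}$$

$$\begin{aligned}\|J[g^F,\Psi^F]-L_FW^F\|_\sharp\le{}&C\sup_RR^{-1/2}\Big(\kappa_{D_R}(g^F-g_{\hat A})[\Psi^F]_{\alpha,D_R}+[\Psi^F-\mathcal C\nabla W^F]_{\alpha,D_R}\Big)\\&+C_*\tau^{1/3}\big(\kappa_{\mathbb S}(g)\|\Psi\|_{C^\alpha}+\|\nabla W\|_{C^\alpha}\big).\end{aligned}\tag{3.3}$$

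*Proof.* *Global bounds.* Split $g$ smoothly into dyadic pieces $g_a$ supported where $a/2\le|x-x'|\le2a$. In the plane, $J[g_a,\Psi]=-\int\nabla_{x'}g_a\cdot(\Psi-Z)$ for any constant $Z$. Choosing $Z=\Psi(x)$ after differentiating gives

$$|J[g_a,\Psi](x)|+a|\nabla J[g_a,\Psi](x)|\le Ca^\alpha\kappa(g)[\Psi]_\alpha,\tag{3.4}$$

where the right side is computed on the disc of radius $2a$ about $x$.

On the sphere, use the divergence-free fields $V_i=e_i\times x$ and the identity $\operatorname{div}\Psi=\sum_iV_i(\Psi V_i)$. This gives (3.4) with $\|\Psi\|_{C^\alpha}$ on the right. Since $\sum_a\min(1,\rho/a)a^\alpha\le C\rho^\alpha$, we get the first assertion. We also get $[L_FW^F]_{\alpha,\mathbb R^2}\le C[\nabla W^F]_{\alpha,\mathbb R^2}\le C\lambda^{-1}\|\nabla W\|_{C^\alpha}$.

*Radii $R\ge R_0$.* Here $R^{-1/2}\le C_*r^{1/2}$, and (2.3) gives

$$r^{1/2}(\tau/\ell+1/\lambda)\le C_*\tau^{1/3}.\tag{3.5}$$

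So the global bounds and (2.5) suffice.

For $R\le R_0$, split the kernels with a smooth cutoff equal to $1$ for $|y-z|\le R_0$ and to $0$ for $|y-z|\ge2R_0$.

*Near parts.* For two points of $D_R$ at distance $\rho$, apply (3.4) with the norms of $D_{R+2a}$, and sum using

$$\sum_a\min(1,\rho/a)\,a^\alpha(R+2a)^{1/2}\le CR^{1/2}\rho^\alpha .$$

This gives the first term of (3.2). For (3.3), apply the same argument to the two terms of $J[g^F-g_{\hat A},\Psi^F]+J[g_{\hat A},\Psi^F-\mathcal C\nabla W^F]$.

*Far parts.* Transfer the far part of $J[g^F,\Psi^F]$ back to $\mathbb S$. There its cutoff has $C^2$ norm at most $C_*$ and vanishes for $|x-x'|\le r_0/12$. After one integration by parts, its $y$-gradient on $D_{R_0}$ is at most $C_*r(\tau/\ell)\kappa_{\mathbb S}(g)\|\Psi\|_\infty$. Integration by parts in the plane bounds the gradient of the far part of $L_FW^F$ by

$$CR_0^{-1}\|\nabla W^F\|_\infty\le C_*r\lambda^{-1}\|\nabla W\|_\infty.$$

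Finally, $R^{-1/2}[f]_{\alpha,D_R}\le CR_0^{1/2}\|\nabla f\|_{L^\infty(D_{R_0})}$ for $R\le R_0$, and (3.5) applies again. ∎

## 4. The a priori estimate

Let $X$ be a smooth solution with $X(0)=X_0\in\mathcal A(\varepsilon,r_0,M)$. Frames always refer to $X_0$.

A *$t$-frame* is a frame with $2t\le\tau\le8t$. For $t\le T$, every point is the centre of one. Indeed, $\tau\ge1/C_*$ at $r=r_0$, $\tau\to0$ as $r\to0$, and halving $r$ divides $\tau$ by at most $4$. Define

$$\|Z\|_F=\lambda^{-1}\Big(\sup_{B(p,r)}|Z|+r^\alpha[Z]_{\alpha,B(p,r)}\Big),\qquad \|W\|_t=\sup_{t\text{-frames }F}\|\nabla W\|_F .$$

We say that $X$ is *controlled at time $t$* if:

* **(H1)** $\|\nabla X(t)-A\|_F\le\delta$ for every $t$-frame.
* **(H2)** $|X(t,x)-X(t,p)-A(x-p)|\le\delta\ell$ on $B(p,r)$ for every frame with $\tau\ge t$.
* **(H3)** $\|X(t)-X_0\|_\infty\le\delta/M$.

**Lemma 8.** Let $X=X(t)$ be controlled, and let $W$ be any smooth map. Then $X\in\mathcal A(2\delta,r_0,2M)$. Let $F$ be a frame with $s=t/\tau\le1$, let $1\le R\le3R_0$, and put $w=(R/s)^\eta$. On $D_R$,

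$$\|\nabla X^F-\hat A\|_\infty+s^\alpha[\nabla X^F]_\alpha\le C\delta w,\qquad X^F\text{ is }Cw\text{-bi-Lipschitz},\tag{4.1}$$

$$\|\nabla W^F\|_\infty+s^\alpha[\nabla W^F]_\alpha\le Cw\|W\|_t.\tag{4.2}$$

On $\mathbb S$,

$$X\text{ is }C_*t^{-\eta}\text{-bi-Lipschitz},\qquad [\nabla X]_\alpha\le C_*t^{-\alpha-\eta},\tag{4.3}$$

$$\|\nabla W\|_\infty+t^\alpha[\nabla W]_\alpha\le C_*t^{-\eta}\|W\|_t,\qquad \|W\|_t\le C_*t^{-\eta}\|\nabla W\|_{C^\alpha}.\tag{4.4}$$

*Proof.* Fix $q\in\mathbb S$, $\rho\le r_0$, and a $t$-frame $F'=(q,r',A')$. If $\rho\le r'$, integrating (H1) along geodesics gives (1.3) for $X$ at $(q,\rho)$, with matrix $A'$ and constant $2\delta$. If $\rho>r'$, any frame $F''=(q,\rho,A'')$ has $\tau''\ge\tau'/2\ge t$ by Lemma 4, so (H2) applies. Together with (H3), this proves the first claim.

Now let $1\le R\le r_0/r$, and let $q,q'\in B(p,Rr)$ with $\rho=|q-q'|\le r_0$. Compare $F$ with $F'$ by Lemma 4. Since $\tau'/\tau\in[2s,8s]$,

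$$sd^{-\eta/4}\le r'/r\le16sd^{\eta/4}.$$

Hence $d\le16(R/s)d^{\eta/4}$, and so $d\le C(R/s)^2$. It follows that

$$|A'-A|\le C\varepsilon w^{1/2}\lambda,\qquad (\lambda'/\lambda)^{\pm1}\le Cw^{1/2},\qquad r'\ge rs/(Cw^{1/2}).$$

By (H1), $|\nabla X(q)-A|\le C\delta w^{1/2}\lambda$. Furthermore,

$$|\nabla X(q)-\nabla X(q')|\le C\delta w\lambda\,(\rho/(rs))^\alpha .$$

This follows from (H1) if $\rho\le r'$, and from the preceding bound at $q$ and $q'$ if $\rho>r'$. The same argument bounds $\nabla W$ and its increments, with $\|W\|_t$ in place of $\delta$.

By the first paragraph and (2.1), $|X(q)-X(q')|$ is at least $\rho\lambda'/(2K)$ if $\rho\le r'$, and at least $\rho\lambda''/(2K)$ otherwise. In the latter case $r'<\rho\le2Rr$, so the pair $F,F''$ also has $d\le C(R/s)^2$. In both cases $|X(q)-X(q')|\ge\lambda\rho/(Cw)$.

With (2.4), these bounds give (4.1) and (4.2). Taking $r=r_0$ and $R=1$, and using (H3) for distant points, gives (4.3) and the first part of (4.4). The second part of (4.4) follows from (2.3). ∎

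**Lemma 9.** Let $X=X(t)$ be controlled, let $t\le\tau\le\tau_*$, and put $s=t/\tau$. For every smooth $W$,

$$\|\tau N(X)^F-L_FX^F\|_\sharp\le C\varepsilon s^{-1/8},\tag{4.5}$$

$$\|\tau J[g_X,D\Sigma(\nabla X)\nabla W]^F-L_FW^F\|_\sharp\le C\delta s^{-1/8}\|W\|_t.\tag{4.6}$$

If $X'$ also satisfies (4.1) in $F$ and (4.3), and $W=X-X'$, then

$$\|\tau(N(X)-N(X'))^F-L_FW^F\|_\sharp\le C\delta s^{-1/8}\|W\|_t.\tag{4.7}$$

If $X'$ merely satisfies (4.3), we still have

$$\|N(X)\|_\infty\le C_*t^{-1/8},\qquad \|N(X)-N(X')\|_\infty\le C_*t^{-1/8}\|X-X'\|_t.\tag{4.8}$$

*Proof.* Fix $1\le R\le3R_0$ and work on $D_R$. The matrices $Z=\nabla X^F/c$ and $Z'=\nabla X'^F/c$ take values in a shell $(Cw)^{-1}\le|Z|\le Cw$. By (1.2), we may modify $\Sigma_F$ outside this shell so that its global $C^3$ norm is at most $Cw^{C_0+3}$. Put $\mathcal R(Z)=\Sigma_F(Z)-\mathcal CZ$, so that $D\mathcal R(\hat A)=0$. By (3.1) and (4.1),

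$$\kappa_{D_R}(g_{X^F}-g_{\hat A})\le C\delta w^7.$$

For $\Psi=\Sigma(\nabla X)$ we have $\Psi^F-\mathcal C\nabla X^F=c\,\mathcal R(Z)$. Hence (2.4) and (4.1) give

$$[\Psi^F]_\alpha\le C\delta w^{C_0+4}s^{-\alpha},\qquad [\Psi^F-\mathcal C\nabla X^F]_\alpha\le C\delta^2w^{C_0+5}s^{-\alpha}.$$

For $\Psi=\Sigma(\nabla X)-\Sigma(\nabla X')$ we have $\Psi^F-\mathcal C\nabla W^F=\mathcal D\nabla W^F$, where

$$\mathcal D=\int_0^1D\mathcal R(\theta Z+(1-\theta)Z')\,d\theta,\qquad \|\mathcal D\|_\infty+s^\alpha[\mathcal D]_\alpha\le C\delta w^{C_0+4}.$$

The same holds for $\Psi=D\Sigma(\nabla X)\nabla W$, with $Z'=Z$. In both cases (4.2) gives

$$\delta[\Psi^F]_\alpha+[\Psi^F-\mathcal C\nabla W^F]_\alpha\le C\delta w^{C_0+5}s^{-\alpha}\|W\|_t .$$

The difference $N(X)-N(X')$ contains one more term, $J[g_X-g_{X'},\Sigma(\nabla X')]$. For this term,

$$\kappa_{D_R}(g_{X^F}-g_{X'^F})\,[\Sigma(\nabla X')^F]_\alpha\le C\delta w^{C_0+11}s^{-\alpha}\|W\|_t .$$

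Every resulting power of $w$ is at most $n_0$, and $w^{n_0}s^{-\alpha}\le R^{1/2}s^{-1/8}$. So the suprema in (3.2) and (3.3) have the required size.

The same chain-rule estimates on $\mathbb S$, using (4.3) and (4.4), bound the global norms in Lemma 7 by $C_*t^{-1/8}$ in the case of (4.5). In the cases of (4.6) and (4.7) they give $C_*t^{-1/8}\|W\|_t$. This proves (4.8). It also completes (4.5)–(4.7), because $C_*\tau^{1/3}t^{-1/8}\le\varepsilon s^{-1/8}$ when $\tau\le\tau_*$. ∎

**Proposition 10.** The smooth solution $X$ exists on $[0,T]$ and is controlled on $(0,T]$. Moreover,

$$X(t)\in\mathcal A(C\varepsilon,r_0,2M),\qquad \|X(t)-X_0\|_\infty\le C_*t^{7/8}.\tag{4.9}$$

*Proof.* Since $X_0$ is a smooth embedding, $\lambda$ is bounded above and below over all frames, with bounds depending on $X_0$. Taylor's formula gives $|\nabla X_0(p)-A|\le C\varepsilon\lambda+O(r)$. So $X$ is controlled for small $t$.

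Suppose $X$ is controlled on $(0,t]$, with $t\le T$. Then (4.8) gives the second bound in (4.9). For $T$ small, this gives (H3), and also (H2) for frames with $\tau>\tau_*$, with $2\varepsilon$ in place of $\delta$.

Now let $t\le\tau\le\tau_*$. We claim that

$$|X_0^F(y)-X_0^F(0)-\hat Ay|\le C\varepsilon\langle y\rangle^{3/2}.$$

For $|y|\le r_0/r$, use a frame at $p$ of radius $r\max(1,|y|)$, together with (2.2) and (2.4). For $|y|\ge r_0/r$, the left side is at most

$$2M/\ell+|y|\le C_*\tau^{-\eta}r^{1/2}|y|^{3/2}\le\varepsilon|y|^{3/2}.$$

Apply Lemma 6 to $U=X^F$, with $s_1=0$, $Z=\hat A$ and the forcing bound (4.5). Return to the sphere using (2.4). We obtain (H2) with $C\varepsilon$ in place of $\delta$. We also obtain $\|\nabla X(t)-A\|_F\le C\varepsilon$ for all frames with $t\le\tau\le16t$.

Since $C\varepsilon\le\delta/2$, all three bounds have improved. The range $t\le\tau\le16t$ contains all $t'$-frames for $t\le t'\le2t$. Continuity of $X$ in $C^2$ therefore propagates control for as long as the solution exists in $[0,T]$. By (4.3) and (E), it exists on all of $[0,T]$.

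The first assertion of (4.9) follows from the first paragraph of the proof of Lemma 8, applied with the improved bounds. ∎

## 5. Stability, smoothing, and proof of Theorem 1

**Proposition 11.** Smooth solutions with data $X_0,X_0'\in\mathcal A(\varepsilon,r_0,M)$ satisfy

$$\sup_{t\le T}\|X(t)-X'(t)\|_\infty\le C_*\sigma,\qquad \sigma=\|X_0-X_0'\|_{C^{1/2}}.$$

*Proof.* By (E) we may assume $\sigma>0$. Put $W=X-X'$ and $t_1=\sigma^{5/3}$. For $t\le2t_1$ the claim follows from (4.9). So assume $2t_1<T$, and set

$$m=\sup_{t_1\le t\le T}t^{3/4}\|W(t)\|_t<\infty,$$

using the frames of $X_0$. For $t\in[t_1,2t_1]$, (4.3) and (4.4) give $t^{3/4}\|W\|_t\le C_*t_1^{5/8}\le C_*\sigma$.

Let $t\ge2t_1$ and let $F$ be a $t$-frame. By (2.3),

$$\sigma r^{1/2}/\ell\le C_*\tau^{3/5-1/2-2\eta}\le\varepsilon.$$

Thus $A$ satisfies (1.3) for $X_0'$ with constant $2\varepsilon$. By the first step of Lemma 4, a frame $F'=(p,r,A')$ of $X_0'$ has $|A'-A|\le C\varepsilon\lambda$ and $\tau'/\tau=1+O(\varepsilon)$. In particular $t\le\tau'$. Lemma 8 for $X'$ in $F'$ therefore gives (4.1) for $X'$ in $F$, at all times up to $t$.

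By (4.7), the function $f=\partial_sW^F-L_FW^F$ satisfies

$$\|f(s')\|_\sharp\le C\delta m\,\tau^{-3/4}s'^{-7/8},\qquad s_1:=t_1/\tau\le s'\le t/\tau .$$

By (4.9),

$$|W^F(s_1,y)-W^F(s_1,0)|\le C_*\ell^{-1}\big(\sigma r^{1/2}+t_1^{7/8}\big)\langle y\rangle^{1/2}.$$

Since $t/\tau-s_1\ge1/16$, Lemma 6 with $Z=0$ and (2.3) yield

$$t^{3/4}\|\nabla W(t)\|_F\le C\delta m+C_*\big(\sigma\tau^{1/4-2\eta}+t_1^{7/8}\tau^{-1/4-2\eta}\big)\le C\delta m+C_*\sigma .$$

The last step uses $\tau\ge t_1$ and $5/8-2\eta\ge3/5$. As $C\delta\le1/2$, we conclude that $m\le C_*\sigma$.

Now (4.8) gives $\|\partial_tW\|_\infty\le C_*\sigma t^{-7/8}$ on $[t_1,T]$. Integrating in time finishes the proof. ∎

**Proposition 12.** Suppose a smooth solution stays in $\mathcal A(\varepsilon,r_0,M)$ on an interval $[0,T')$ of any length. Then $\|\nabla X(t)\|_{C^{k,\alpha}}\le C_*(k,t_0)$ for $0<t_0\le t<T'$.

*Proof.* We may restart Proposition 10 at any time. So (4.3) gives the case $k=0$, together with a bi-Lipschitz bound. Assume the result for $k-1$, and let $C_*$ now depend also on $k,t_0$.

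Let $V^k$ be a product of $k$ rotation fields. Then $V^kX=\partial_{\theta_1}\cdots\partial_{\theta_k}(X\circ O_\theta)|_{\theta=0}$ for a product $O_\theta$ of rotations. Differentiate the identity $N(X)\circ O_\theta=N(X\circ O_\theta)$ to get

$$\partial_tV^kX=J[g_X,D\Sigma(\nabla X)\nabla V^kX]+e_k .$$

Here $e_k$ is a finite sum of terms $J[g,\Psi]$. Each $\Psi$ involves only $\nabla V^jX$ with $j<k$. Each $g$ is $\nabla^iG(X(x)-X(x'))$ applied to $i$ increments $V^{j}X(x)-V^{j}X(x')$, whose orders $j\geq1$ sum to at most $k$. By Lemma 7 and the induction hypothesis,

$$\|e_k\|_{C^\alpha}\le C_*(1+\|\nabla V^kX\|_\infty)\qquad(t\ge t_0/2).$$

Restart the solution a time $a\le\min(T,t_0/2)$ before the time of interest, and call the restart time $0$. Put $W=tV^kX$ and $m=\sup_{0<t\le a}t^{3/4}\|W\|_t$, which is finite by (4.4). Then $W(0)=0$ and

$$\partial_tW=J[g_X,D\Sigma(\nabla X)\nabla W]+e,\qquad [e]_\alpha\le C_*(1+t^{-3/4-\eta}m).$$

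In a frame, $\|\tau e^F\|_\sharp\le(\tau/\ell)r^\alpha[e]_\alpha\le C_*\tau^{\alpha-3\eta}[e]_\alpha$. Lemma 6 and (4.6) now give

$$m\le C\delta m+C_*+C_*a^{\alpha-4\eta}m .$$

Fixing $a$ small yields $m\le C_*$. Then (4.4) bounds $\|\nabla V^kX(a)\|_{C^\alpha}$. ∎

**Proof of Theorem 1.** Approximate $X_0$ by Lemma 5, and solve from each approximation by [2]. A sufficiently small time shift changes the datum arbitrarily little in $C^1$. We thus obtain smooth solutions whose data lie in $\mathcal A(C\varepsilon,r_0,3M)$ and tend to $X_0$ in $C^{1/2}$.

By Proposition 10, these solutions exist on a common interval $[0,T]$ and stay in $\mathcal A(C_1\varepsilon,r_0,6M)$. We set $\varepsilon_0=\varepsilon_1/C_1$. By Proposition 11 they converge uniformly on $[0,T]\times\mathbb S$. By Proposition 12 and (4.3), for $t>0$ they converge in every $C^k$ to embeddings. The limit is a solution satisfying (a) and (c).

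For (b), let $\tilde X$ be a competitor. For small $t'>0$, the maps $X(t')$ and $\tilde X(t')$ lie in one fixed class $\mathcal A(\varepsilon_1,r_0',M')$. Both tend to $X_0$ uniformly, hence in $C^{1/2}$. Apply Proposition 11 from time $t'$ and let $t'\to0$. The two solutions agree for a short time, and afterwards by (E). ∎

## 6. Proof of Theorem 2

### The linearization

Let $E=r_\infty\mathrm{id}$ and $\beta=\beta(\sqrt2r_\infty)$, and let $\nu$ be as in Theorem 2. Let $\mathbf n_X=\partial_1X\times\partial_2X$, computed in an oriented orthonormal tangent basis. Since $G$ is divergence free, $\int g_X\mathbf n_X\,dx'=0$. Therefore

$$N(X)=\int g_X\big(\operatorname{div}\Sigma(\nabla X)+2\nu\,\mathbf n_X\big)\,dx'.$$

The bracket is minus the $L^2$ gradient of $\mathcal E-2\nu\mathrm{Vol}$, and it vanishes at $E$. Its derivative at $E$ is $-\nu r_\infty H$, where

$$HY=-\Delta Y-2\mathcal MY-\tfrac\beta2\operatorname{div}\big((\operatorname{tr}\nabla Y)P_x\big),\qquad \mathcal MY=(\operatorname{tr}\nabla Y)x-(\nabla Y)^Tx .$$

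Hence $L:=DN(E)=-\nu\mathcal SH$, where $\mathcal S$ is the Stokes single layer operator of the unit sphere.

For a spherical harmonic $h$ of degree $k$, consider the fields in the table below. Let $\mathcal V_k$ be their span, so that $L^2(\mathbb S;\mathbb R^3)=\bigoplus_k\mathcal V_k$ and $\mathcal V_0=\mathbb Rx$. The three middle columns list eigenvalues.

| $Y$ | $-\Delta$ | $\mathcal M$ | $\mathcal S$ | $\operatorname{tr}\nabla Y$ |
|---|---|---|---|---|
| $(k+1)hx-\nabla h$ | $(k+1)(k+2)$ | $k+2$ | $\frac k{(2k+1)(2k+3)}$ | $(k+1)(k+2)h$ |
| $khx+\nabla h$ | $k(k-1)$ | $1-k$ | $\frac{k+1}{(2k-1)(2k+1)}$ | $-k(k-1)h$ |
| $x\times\nabla h$ | $k(k+1)$ | $1$ | $\frac1{2k+1}$ | $0$ |

The $\mathcal S$ column is [6, Theorem 2]. The components of the three fields are harmonics of degrees $k+1$, $k-1$ and $k$, which gives the $-\Delta$ column. The $\mathcal M$ column follows from $\mathcal M(hx)=2hx-\nabla h$ and, for tangent $Y$, from $\mathcal MY=(\operatorname{div}Y)x+Y$.

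Since $\operatorname{div}(hP_x)=\nabla h-2hx$, the symmetric operator $H$ preserves $\mathcal V_k$. On this space

$$\langle HY,Y\rangle=(k-1)(k+2)\|Y\|_{L^2}^2+\tfrac\beta2\|\operatorname{tr}\nabla Y\|_{L^2}^2 .\tag{6.1}$$

Writing $Y_k$ for the $\mathcal V_k$ component of $Y$, the operator $L$ is self-adjoint for the norm

$$\|Y\|^2=\|Y_0\|_{L^2}^2+\sum_{k\ge1}k^{-1}\langle\mathcal S^{-1}Y_k,Y_k\rangle,$$

which is equivalent to the $L^2$ norm. The spectrum of $-L$ is as follows.

* On $\mathcal V_0$, $L=0$.
* On $\mathcal V_1$, $L$ vanishes on translations and rotations. On the fields $2hx-\nabla h$, we have $H=3\beta$ and $\mathcal S=1/15$, so $-L=\nu\beta/5$.
* On $\mathcal V_k$ with $k\ge2$ and $\beta\ge0$,
$$-L\ge\nu\frac{k(k-1)(k+2)}{(2k+1)(2k+3)}\ge\frac{8\nu}{35}.$$
The value $8\nu/35$ is attained when $\beta=0$.

Under the hypotheses of (a), and for $r_\infty$ near $1$, it follows that $\ker L=\mathcal V_0\oplus\mathcal K$. Here $\mathcal K$ is the tangent space at $E$ to the family $\{b+r_\infty\psi:b\in\mathbb R^3,\psi\in\mathcal G\}$. The gap $\omega$ is as stated. The semigroup $e^{tL}$ is bounded on each Sobolev space $H^k$, and it is bounded from $L^2$ to $H^k$ for $t\ge1/2$.

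### Proof of (a)

Constants may now depend on $\mathcal T,K,r_0$. For small $\mu$, both $X_0$ and $\mathrm{id}$ lie in $\mathcal A(\varepsilon_0,r_0,M)$ with $M=3/r_0$. Interpolation with the $C^{3/4}$ bound gives $\sigma:=\|X_0-\mathrm{id}\|_{C^{1/2}}\le C\mu^{1/3}$. Put $t_0=T/2\le1/2$. Since $\mathrm{id}$ is stationary, Theorem 1 and interpolation give

$$\|X(t_0)-\mathrm{id}\|_\infty+|r_\infty-1|\le C\sigma,\qquad \|X(t_0)-\mathrm{id}\|_{C^1}\le C\sigma^{1/2}.$$

Fix a small $\mu_1$ such that the $C^1$ ball of radius $\mu_1$ about $\mathrm{id}$ lies in $\mathcal A(\varepsilon_1,r_0,6M)$. Let $[t_0,t^*)$ be the maximal interval on which $X$ exists and stays in this open ball. By Proposition 12, all $C^k$ norms of $X$ are bounded there, independently of $t^*$. By Proposition 10, $t^*$ can be finite only if $X$ reaches the boundary of the ball.

*The remainder.* For $Y$ small in $C^1$ and bounded in every $C^k$,

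$$\|N(E+Y)-LY\|_{C^k}\le C_k\|Y\|_{C^{k+2}}^2\le C_k\|Y\|^{3/2}.\tag{6.2}$$

For the first inequality, differentiate $N((E+\vartheta Y)\circ O_\theta)$ twice in $\vartheta$ and up to $k$ times in $\theta$. Each resulting term integrates a kernel of size $O(|x-x'|^{-1})$ against a bounded density, and it contains two factors bounded by $\|Y\|_{C^{k+2}}$. Taylor's formula in $\vartheta$ gives the bound. The second inequality is interpolation.

*The iteration.* The equation is invariant under $X\mapsto X\circ\psi^{-1}-b$ for $\psi\in\mathcal G$. In the Hookean case this is the conformal invariance of $\Delta X\,dx$. Starting from $(b_0,\psi_0)=(0,\mathrm{id})$, we construct parameters $(b_n,\psi_n)$ near $(0,\mathrm{id})$. Set

$$Y^n(t)=X(t_0+n+t)\circ\psi_n^{-1}-b_n-E,\qquad d_n=\|Y^n(0)\|,$$

so that $d_0\le C\sigma$. The following estimates apply as long as the times involved are less than $t^*$.

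Since $L\le0$, (6.2) gives $\|Y^n(t)\|\le2d_n$ for $0\le t\le2$ when $d_n$ is small. Duhamel's formula then gives

$$\|Y^n(t)-e^{tL}Y^n(0)\|_{H^k}\le C_kd_n^{3/2}\quad(0\le t\le2),\qquad \|Y^n(t)\|_{C^k}\le C_kd_n\quad(\tfrac12\le t\le2).\tag{6.3}$$

The surfaces $E+Y^n$ and $E$ enclose the same volume. Hence $|\int Y^n\cdot x|\le C\|Y^n\|_{C^1}^2\le Cd_n^{3/2}$, which bounds the $\mathcal V_0$ component. With $\Pi$ the orthogonal projection onto $\mathcal K$, we obtain

$$\|Y^n(1)-\Pi Y^n(0)\|\le e^{-\omega}d_n+Cd_n^{3/2}.$$

Choose $(b,\psi)$ within $Cd_n$ of $(0,\mathrm{id})$ such that $b+r_\infty\psi=E+\Pi Y^n(0)+O(d_n^2)$ in $C^1$. Put $b_{n+1}=b_n+b$ and $\psi_{n+1}=\psi\circ\psi_n$. Then

$$Y^{n+1}(0)=\big(E+Y^n(1)-b-r_\infty\psi\big)\circ\psi^{-1}.$$

The bracket is $O(d_n)$ in $C^1$, so composition with $\psi^{-1}$ changes it by $O(d_n^2)$. Therefore

$$d_{n+1}\le e^{-\omega}d_n\big(1+Cd_n^{1/2}\big).$$

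For small $\sigma$, this first gives $d_n\le d_0e^{-\omega n/2}$. The product $\prod_n(1+Cd_n^{1/2})$ is then bounded, so $d_n\le C\sigma e^{-\omega n}$. The parameters stay within $C\sigma$ of $(0,\mathrm{id})$, which justifies the induction.

It follows that $\|X-\mathrm{id}\|_{L^2}\le C\sigma$ on $[t_0,t^*)$. By interpolation, $\|X-\mathrm{id}\|_{C^1}\le C\sigma^{1/2}<\mu_1/2$ there. Thus $t^*=\infty$.

Finally, $(b_n,\psi_n)$ converges with error at most $C\sigma e^{-\omega n}$. Together with the second bound in (6.3), this proves the decay estimate for all $t\ge1$. ∎

### Proof of (b)

Take $r_\infty=1$ and $\beta<0$. Then $L$ has the positive eigenvalue $\nu|\beta|/5$.

Let $\psi_a$ be the Möbius flow generated by $Y=\nabla x_3\in\mathcal V_1$. Volume is constant along this flow, and $\mathrm{id}$ is a critical point of $\mathcal E-2\nu\mathrm{Vol}$. So the first derivative of $\mathcal E(\psi_a)$ vanishes at $a=0$, and by (6.1)

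$$\frac{d^2}{da^2}\mathcal E(\psi_a)\Big|_{a=0}=\nu\langle HY,Y\rangle=2\nu\beta\|x_3\|_{L^2}^2<0.$$

Thus $\mathcal E(\psi_a)<\mathcal E(\mathrm{id})$ for small $a\ne0$. If the solution from $\psi_a$ converged in $C^1$ to $b+rOx$, volume conservation would force $r=1$. The limit would then have energy $\mathcal E(\mathrm{id})$, which is impossible because the energy does not increase. ∎

## 7. Quasiconformal and fractal data

**Proof of Corollary 3.** We use three classical facts [9, 10]. Normalized quasiconformal maps of $\mathbb R^3$ with bounded dilatation form a compact family. The dilatation is lower semicontinuous. Every $1$-quasiconformal homeomorphism of $\mathbb R^3$ is a similarity.

Consequently, for each $\theta>0$ there is $\epsilon>0$ with the following property. If $f$ is $(1+\epsilon)$-quasiconformal, then on every ball of radius $r$ there is a similarity $S$, of some ratio $a$, with $|f-S|\le\theta ar$.

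For a ball centred at $p\in\mathbb S$, take $A=(DS)P_p$. The error in (1.3) is at most $(2\theta+r/2)ar$. So for small $\theta$, the map $f|_{\mathbb S}$ is $(2,\varepsilon_0)$-affine below $\varepsilon_0$.

For the unit ball we get $\|S^{-1}f-\mathrm{id}\|_{L^\infty(\mathbb S)}\le\theta$. Thus Theorem 2 applies to $S^{-1}f$ if $\theta\le\mu$. The Hookean equation is invariant under similarities, up to a rescaling of time, which gives the result for $f$. ∎

**A fractal datum.** For every $\epsilon>0$ there is a $(1+\epsilon)$-quasiconformal $f$ with $\dim_Hf(\mathbb S)>2$. We include a construction, of the usual snowflake type.

Take the graph of a small, nonzero, smooth radial bump supported in $\{1/4<|y|<1/2\}$. Solving an ODE in the radial variable gives a conformal parametrization $u$ of this graph. It is $C^2$-close to the inclusion of the plane and equals it for $|y|\ge1/2$.

Put $a=|\partial_1u|$ and let $n$ be the unit normal. Using a cutoff in $z$, extend $u(y)+z\,a(y)n(y)$ to a diffeomorphism $f_0$ of $\mathbb R^3$ that is $C^1$-close to the identity and equals it outside the unit ball $\mathbb B$. On the plane, $Df_0$ is a similarity of ratio $a$. Also $\int_{D_1}a^2>\pi$, because the bump adds area.

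By Vitali's covering theorem, there is a fixed $\theta<1$ for which we can find finitely many disjoint balls in $\mathbb B$, with centres $y_i$ in the plane and arbitrarily small radii $\rho_i$, such that

$$\sum_i\big(\theta\rho_i\,a(y_i)\big)^2>1.\tag{7.1}$$

Using cutoffs in these balls, replace $f_0$ by its tangent similarity at $y_i$ on the concentric ball $\mathbb B_i$ of radius $\theta\rho_i$. This changes $f_0$ by $O(\max\rho_i)$ in $C^1$, so we may assume its dilatation is at most $1+\epsilon$.

Let $S_i$ be the homothety taking $\mathbb B$ onto $\mathbb B_i$. Define $f_{n+1}=f_0S_if_nS_i^{-1}$ on $\mathbb B_i$, and $f_{n+1}=f_0$ elsewhere. These maps are $(1+\epsilon)$-quasiconformal. They converge uniformly to a map $f$ with the same dilatation bound, and $fS_i=f_0S_if$ on $\mathbb B$.

The image of the plane under $f$ therefore contains the attractor of the similarities $f_0S_i$, which have disjoint images in $\mathbb B$. By (7.1) and Moran's formula, this attractor has dimension larger than $2$. Finally, conjugate $f$ by a Möbius map that sends the plane to $\mathbb S$ and has its pole outside $\mathbb B$. This preserves both the dilatation and the dimension.
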